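\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\d{\partial}
\def\eps{\varepsilon}
\def\l{\lambda}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\Jac{{\mathcal J}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{hyp}{Assumptions}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Semi-classical limit with vorticity]{Semi-classical limit of the Gross--Pitaevskii equation for flows with vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
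We show that smooth compressible Euler flows with non-zero vorticity are semi-classical limits of the Gross--Pitaevskii equation, in dimensions two and three, with a non-trivial condition at infinity or in a harmonic trap. The wave function then carries about $1/\eps$ quantized vortices. We compute the least energy these vortices can have, and prove that if it is minimal initially, it remains minimal while the Euler flow is smooth. As consequences, Feynman's rule for the density of vortex lines holds at every time and, in the absence of vacuum, the first quantum correction to the Euler equations is the vortex tension of Bekarevich and Khalatnikov. When there are fewer vortices, we also describe the wave function itself.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the limit $\eps\to0$ in
\begin{equation}\label{eq:gp}
 i\eps\d_tu^\eps+\frac{\eps^2}{2}\Delta u^\eps=Vu^\eps+\left(|u^\eps|^2-1\right)u^\eps,\qquad x\in\R^n,\ n\in\{2,3\}.
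\end{equation}
The density $|u^\eps|^2$ and the current $J^\eps=\eps\IM(\overline{u^\eps}\nabla u^\eps)$ should converge to $\rho$ and $\rho v$, where
\begin{equation}\label{eq:euler}
 \d_t\rho+\DIV(\rho v)=0,\qquad \d_tv+v\cdot\nabla v+\nabla(\rho+V)=0.
\end{equation}
This has been justified by WKB analysis \cite{Gr,AC} and by modulated energy estimates \cite{LZ,AC}; see \cite{LS} for a rotating frame. These works deal with data $a_0^\eps e^{i\phi_0/\eps}$, and reach potential flows only.

A superfluid can nevertheless imitate a rotational flow, by means of vortex lines of circulation $2\pi\eps$. Feynman's rule \cite{Fe} asserts that their length per unit volume is $|\omega|/(2\pi\eps)$, where $\omega=\curl v$. Taking this rule as a postulate, Bekarevich and Khalatnikov \cite{BK} added to \eqref{eq:euler} a force due to the tension of the lines. For the postulate to be consistent with \eqref{eq:gp}, the lines must stay aligned with $\omega$ while the flow stretches them, instead of forming a tangle. We prove that they do.

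\subsection{Rotational flows}

We write $\mu_\pm=\max(\pm\mu,0)$ and $H^\infty=\cap_sH^s(\R^n)$.

\begin{hyp}
We are given $\mu,v\in C^\infty([0,T]\times\R^n)$ such that $\rho=\mu_+$ and $v$ solve \eqref{eq:euler} in $\{\mu>0\}$, and one of the following holds.
\begin{itemize}
\item[(A)] Non-trivial condition at infinity: $V=0$, $\inf\mu>0$, $\mu-1$ and $v$ belong to $C([0,T];H^\infty)$, and $\omega(0)$ has compact support.
\item[(B)] Harmonic trap: $V$ is a positive definite quadratic form, $\nabla\mu\ne0$ on $\{\mu=0\}$, and $v=0$, $\mu=1-V<0$ outside a fixed ball.
\end{itemize}
\end{hyp}

In case (B), the values in the vacuum are auxiliary. Any flow in a bounded region which is smooth up to a smooth free boundary, where $\rho=0$ and $\nabla\rho\neq0$, can be extended in this way.

In case (A), we take initial data such that $u^\eps\in L^\infty$, $\nabla u^\eps\in H^1$ and $|u^\eps|^2-1\in L^2$. In case (B), we require $u^\eps\in H^2$ and $|x|^2u^\eps\in L^2$. Then \eqref{eq:gp} has a global solution in the same class, with conserved energy \cite{Ge,Ca}. When $n=2$, functions are viewed as functions on $\R^3$ independent of $x_3$ whenever this is convenient; $\omega$ is then vertical.

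Let $D=\eps\nabla-iv$, and set
\begin{gather*}
 q^\eps=|u^\eps|^2-\rho,\qquad j^\eps=\IM(\overline{u^\eps}Du^\eps)=J^\eps-|u^\eps|^2v,\qquad
 \Pi^\eps=\RE(Du^\eps\otimes\overline{Du^\eps}),\\
 e^\eps=\frac12|Du^\eps|^2+\frac12(q^\eps)^2+\mu_-|u^\eps|^2,\qquad H^\eps(t)=\int_{\R^n}e^\eps(t,x)\,dx.
\end{gather*}
The modulated energy $H^\eps$ controls $|u^\eps|^2-\rho$ in $L^2$ and $J^\eps-\rho v$ in $L^1_{\rm loc}$. In $\{\rho>0\}$, the quantum vorticity is
\[
 \omega^\eps=\curl(v+w^\eps),\qquad w^\eps=j^\eps/\rho .
\]
Its flux through a disc on whose boundary $|u^\eps|^2=\rho$ is $2\pi\eps$ times the degree of $u^\eps$. Fix a radial $\chi\in C^\infty(\R^3)$ of integral one, positive in the open unit ball $B_1$ and zero outside, and let $\chi_r=r^{-3}\chi(\cdot/r)$. Finally, put
\[
 \l=\eps|\log\eps|,\qquad L(t)=\frac14\int_{\R^n}\rho|\omega|\,dx,\qquad
 \Sigma(\xi)=|\xi|I-\frac{\xi\otimes\xi}{|\xi|},\quad\Sigma(0)=0 .
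\]

\begin{theorem}\label{theo:main}
Under the above assumptions, the following holds as $\eps\to0$.
\begin{enumerate}
\item If $H^\eps(0)=O(\l)$, then $H^\eps=O(\l)$ uniformly on $[0,T]$, and for every $t\in[0,T]$, $\liminf H^\eps(t)/\l\ge L(t)$.
\item There exist smooth initial data such that
\begin{gather}
 H^\eps(0)/\l\to L(0),\label{eq:prep}\\
 \|q^\eps(0)\|_{H^{-2}}+\|j^\eps(0)\|_{H^{-2}}=o(\l).\label{eq:prep2}
\end{gather}
\item For all data satisfying \eqref{eq:prep}, $H^\eps/\l\to L$ uniformly on $[0,T]$, and
\begin{equation}\label{eq:stress}
 \frac{\Pi^\eps}{\l}\rightharpoonup\frac14\rho\,\Sigma(\omega),\qquad \frac{(q^\eps)^2}{\l}\rightharpoonup0,
\end{equation}
against bounded continuous functions on $[0,T]\times\R^n$. Moreover, Feynman's rule holds: if $r=\eps^{1/2+o(1)}$ and $r=o(\sqrt\eps)$, then for every $t\in[0,T]$,
\begin{equation}\label{eq:feynman}
 |\omega^\eps(t)*\chi_r|\rightharpoonup|\omega(t)|\quad\text{as measures on }\{\rho(t)>0\}.
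\end{equation}
\end{enumerate}
\end{theorem}

The mean distance between the lines is of order $\sqrt\eps$. Thus \eqref{eq:feynman} counts their unsigned length, at a resolution finer than their mean spacing.

\begin{corollary}[Vortex tension]\label{cor:BK}
In case {\rm(A)}, assume \eqref{eq:prep} and \eqref{eq:prep2}. Then for every $t\in[0,T]$, weakly in $H^{-3}$,
\[
 \frac{|u^\eps|^2-\rho}{\eps|\log\eps|}\rightharpoonup\rho_1,\qquad
 \frac{J^\eps-\rho v}{\eps|\log\eps|}\rightharpoonup\rho_1v+\rho v_1,
\]
where $(\rho_1,v_1)$ vanishes at $t=0$ and solves
\begin{equation}\label{eq:lin}
\left\{\begin{aligned}
 &\d_t\rho_1+\DIV(\rho_1v+\rho v_1)=0,\\
 &\d_tv_1+v\cdot\nabla v_1+v_1\cdot\nabla v+\nabla\rho_1=f,
\end{aligned}\right.
\end{equation}
with $f=-\frac1{4\rho}\DIV(\rho\,\Sigma(\omega))$.
\end{corollary}

\begin{remark}
Where $\omega\ne0$, we have $f=-\frac14\nabla|\omega|-\frac1{4\rho}\,\omega\times\curl(\rho\,\omega/|\omega|)$. So $\l f$ is the force of \cite{BK} at zero temperature.
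\end{remark}

\begin{remark}
Let $V=\frac12Mx\cdot x$, and let the matrix $F(t)$ solve $\ddot F+MF={}^tF^{-1}/\det F$, with $\det F(0)>0$. It exists for all time, because $\frac12|\dot F|^2+\frac12MF:F+1/\det F$ is conserved. Then
\[
 v=\dot FF^{-1}x,\qquad \rho=\frac{(1-|F^{-1}x|^2)_+}{2\det F}
\]
solve \eqref{eq:euler} in $\{\rho>0\}$, and case (B) applies with $T$ arbitrary. This justifies, on every finite time interval, the rotational hydrodynamics used for trapped condensates containing many vortices \cite{CoSt}.
\end{remark}

Earlier derivations of flows with vorticity from \eqref{eq:gp} concern incompressible regimes. Jerrard and Spirn \cite{JSp} treat a number $N$ of planar vortices that grows very slowly. Serfaty \cite{Se} treats $|\log\eps|\ll N\ll1/\eps$, and points out that compressibility should appear beyond this range. Here $N$ is of order $1/\eps$. Static counterparts of the energy $\l L$ appear in \cite{SS0,CY,Ka}; see also \cite{BJOS}.

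As in \cite{Se}, the bound $H^\eps=O(\l)$ follows from a plain Gronwall argument. The difficulty is the third point of Theorem~\ref{theo:main}, which requires the stress $\Pi^\eps$ at the order of the energy of the lines. Static arguments bound its distance to the stress of ideal lines only by the \emph{square root} of the excess energy, and Gronwall's lemma then gives nothing. This obstruction goes back to Jerrard's study of a single filament \cite{Je}; see \cite{DJMW} for recent work on that problem. Theorem~\ref{theo:local} below gives a \emph{linear} bound for solutions of \eqref{eq:gp}. It comes from the momentum balance, tested against divergence-free fields which depend nonlinearly on the solution. No individual vortex has to be tracked.

\subsection{The wave function}

Consider case (A) with $\omega=0$. Then $v=\nabla\phi$, where $\d_t\phi+\frac12|v|^2+\rho-1=0$. In \cite{AC}, the wave function is described for amplitudes that are smooth uniformly in $\eps$, which excludes vortex cores of size $\eps$. A bound on the modulated energy turns out to be enough.

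Write $u^\eps(0)=a_0^\eps e^{i\phi(0)/\eps}$. Let $(\tilde q,\tilde w)$ solve \eqref{eq:lin} with $f=0$ and data $(q^\eps,w^\eps)(0)$. Define $\tilde a$ and $\phi_1$, which depend on $\eps$, by
\[
 \d_t\tilde a+v\cdot\nabla\tilde a+\tfrac12\tilde a\DIV v=0,\quad\tilde a(0)=a_0^\eps;\qquad
 \d_t\phi_1+v\cdot\nabla\phi_1=-\tilde q/\eps,\quad\phi_1(0)=0.
\]

\begin{theorem}\label{theo:wave}
If $a_0^\eps$ is bounded in $L^\infty$ and $h:=H^\eps(0)+\eps^2\le1$, then
\[
 \sup_{[0,T]}\big\|u^\eps-\tilde a\,e^{i\phi_1}e^{i\phi/\eps}\big\|_{L^2}\le C\,h^{7/12}\eps^{-1}.
\]
\end{theorem}

For finitely many vortices or vortex rings, $h=O(\eps^2|\log\eps|)$ and the error is $O(\eps^{1/6}|\log\eps|^{7/12})$. The zeros of $\tilde a$ move with the compressible flow, as in Helmholtz's law.

\begin{remark}
We prove nothing after the Euler flow becomes singular. In the regime of Theorem~\ref{theo:main}, we do not describe the phase of $u^\eps$. The exponent $7/12$ is not claimed to be optimal.
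\end{remark}

\subsection{Structure of the paper}

The basic identities are derived in \S\ref{sec:mod}, and the initial data are built in \S\ref{sec:data}. In \S\ref{sec:static} we compare energy and vorticity at a fixed time. The estimate on the stress is proved in \S\ref{sec:stress}. Theorem~\ref{theo:main} and Corollary~\ref{cor:BK} are deduced in \S\ref{sec:semi}, and Theorem~\ref{theo:wave} is proved in \S\ref{sec:wave}. We usually omit the superscript $\eps$.

\section{The modulated energy}\label{sec:mod}

We follow the method of \cite{Br,LZ}, which does not require $v$ to be a gradient. With $\varrho=|u|^2$, the balance of mass and momentum reads
\begin{equation}\label{eq:cons}
\begin{aligned}
 &\d_t\varrho+\DIV J=0,\\
 &\d_tJ+\DIV(\Pi+j\otimes v+v\otimes j+\varrho\,v\otimes v)+\varrho\nabla(\varrho+V)=\frac{\eps^2}4\nabla\Delta\varrho .
\end{aligned}
\end{equation}
Let $S=\Pi+\frac12q^2I$. Substituting $J=\rho w+\varrho v$ and using \eqref{eq:euler}, we find in $\{\rho>0\}$:
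\begin{equation}\label{eq:w}
\begin{aligned}
 &\d_tq+\DIV(qv+\rho w)=0,\\
 &\d_tw+v\cdot\nabla w+w\cdot\nabla v+\nabla q=-\frac1\rho\DIV S+\frac{\eps^2}{4\rho}\nabla\Delta(\rho+q).
\end{aligned}
\end{equation}
Since $|j|\le|u||Du|$, we also have, on compact subsets of $\{\rho>0\}$,
\begin{equation}\label{eq:wbound}
 |w|\le Ce^{1/2}\ \text{ where }|q|\le1,\qquad |w|\le C|q||Du|\le Ce\ \text{ where }|q|>1.
\end{equation}

\begin{lemma}\label{lem:H}
For every continuous $g$ with values in $[0,1]$ which vanishes in $\{\mu\le0\}$,
\begin{equation}\label{eq:dH}
 \Big|\dot H+\int g\,\nabla v:S\,dx\Big|\le C\int(1-g)e\,dx+C\eps^2(1+H),
\end{equation}
with $C$ independent of $g$. In particular $H(t)\le C(H(0)+\eps^2)$. Moreover,
\begin{equation}\label{eq:dL}
 \dot L=-\frac14\int\rho\,\nabla v:\Sigma(\omega)\,dx .
\end{equation}
\end{lemma}

\begin{proof}
The density $e$ is the sum of the energy density $\frac{\eps^2}2|\nabla u|^2+V\varrho+\frac12(\varrho-1)^2$ and of
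\[
 -J\cdot v+\varrho\big(\tfrac12|v|^2+1-\mu-V\big)+\tfrac12(\rho^2-1);
\]
in case (B), drop the constants $\pm\frac12$ before integrating. Conservation of energy, \eqref{eq:cons} and $\int\rho\,\d_t\rho=-\frac12\int\rho^2\DIV v$ give
\[
 \dot H=-\int\nabla v:S-\int(j\cdot R_1+\varrho R_0)+\frac{\eps^2}4\int(\varrho-1)\Delta\DIV v,
\]
where $R_1=\d_tv+v\cdot\nabla v+\nabla(\mu+V)$ and $R_0=\d_t\mu+v\cdot\nabla\mu+\rho\DIV v$. In case (A), $R_0$ and $R_1$ are zero. In case (B), they are Lipschitz, compactly supported, and zero in $\{\mu\ge0\}$. As $\nabla\mu\ne0$ on $\{\mu=0\}$, they are $O(\min(\mu_-,1))$. Hence $|j\cdot R_1+\varrho R_0|\le Ce\,\mathbf 1_{\mu<0}$, and \eqref{eq:dH} follows. The bound on $H$ is obtained with $g=0$.

The flow of $v$ transports $\rho\,dx$. Along its trajectories in the fluid, $\dot\omega=\omega\cdot\nabla v-\omega\DIV v$, so $\frac{d}{dt}|\omega|=-\nabla v:\Sigma(\omega)$. This gives \eqref{eq:dL}.
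\end{proof}

\section{Construction of the initial data}\label{sec:data}

We prove the second point of Theorem~\ref{theo:main}; here $t=0$. We use the phase of a random superposition of Gaussian beams. This choice is suggested by the equidistribution of zeros of random holomorphic sections \cite{SZ}.

Fix $\delta\in\,]0,1[$. Let $\mathsf G(x)=(|\omega|^2I-\omega\otimes\omega+\delta^2I)^{1/2}$, restricted to the plane if $n=2$. The $L^2$-normalized Gaussian $b(x,z)=c(x)e^{-\mathsf G(x)z\cdot z/4}$ satisfies
\[
 \int_{\R^n}\Big(|\nabla_zb|^2+\frac14|z\times\omega|^2b^2\Big)dz
 =\frac14\tr\big(\mathsf G+\Sigma(\omega)^2\mathsf G^{-1}\big)\le|\omega|+\frac34\delta .
\]
After truncating and normalizing again, $b$ is smooth, even in $z$, supported in $|z|\le R_\delta$, and the above integral is at most $|\omega|+\delta$. Set
\[
 \varphi(x,y)=\eps^{-n/4}b\Big(x,\frac{x-y}{\sqrt\eps}\Big)e^{i\Phi(x,y)/\eps},\qquad
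 \Phi(x,y)=\int_0^1v(y+s(x-y))\cdot(x-y)\,ds .
\]
We have $\nabla_x\Phi=v(x)+\frac12(x-y)\times\omega(x)+O(|x-y|^2)$. Therefore, with $z=(x-y)/\sqrt\eps$,
\[
 D_x\varphi=\eps^{-n/4}e^{i\Phi/\eps}\Big(\sqrt\eps\big(\nabla_zb+\tfrac i2(z\times\omega)b\big)+O(\eps)\mathbf 1_{|z|\le R_\delta}\Big).
\]
The $O$'s in this section may depend on $\delta$. Using the parity of $b$, we get
\begin{equation}\label{eq:cov}
 \int|\varphi|^2dy=1,\quad \int\overline\varphi\,D_x\varphi\,dy=O(\eps),\quad
 \int|D_x\varphi|^2dy\le\eps(|\omega|+\delta)+O(\eps^{3/2}).
\end{equation}
Let $\xi(x)=\int\varphi(x,y)\,dW(y)$, where $W$ is a standard complex white noise. This field is almost surely smooth. Let $\xi_0$ be an independent standard complex Gaussian variable.

In case (A), $v=\nabla\phi$ outside some ball. (If $n=2$, the circulation on large circles is constant, and it is zero because $v\in L^2$.) Choose a smooth $\vartheta$, equal to $0$ near that closed ball and to $\pi/2$ outside a larger ball $\mathcal B$. In case (B), let $\vartheta=0$, and let $\mathcal B$ contain the support of $\rho$. Define
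\[
 \psi=\xi\cos\vartheta+\xi_0e^{i\phi/\eps}\sin\vartheta .
\]
For each $x$, $\psi(x)$ is a standard complex Gaussian variable, so $|\psi(x)|^2$ is exponential with mean one. By \eqref{eq:cov} and Gaussian regression, $D\psi(x)=Z+Y$, where $Z$ is a circular Gaussian vector independent of $(\xi(x),\xi_0)$, $Y$ is a function of $(\xi(x),\xi_0)$, and
\[
 \E|Z|^2\le\eps(|\omega|+\delta)+O(\eps^{3/2}),\qquad |Y|=O(\eps)\,(|\xi(x)|+|\xi_0|).
\]

Take smooth functions $\beta,\zeta$ with values in $[0,1]$, such that $\beta(s)=s$ for small $s\ge0$, $\beta=1$ on $[1,\infty[$, $\zeta=0$ on $]-\infty,1]$ and $\zeta=1$ on $[2,\infty[$. Our datum is
\[
 u=a\,\psi^\flat,\qquad a=\sqrt\rho\,\zeta(\mu/\eps),\qquad \psi^\flat=\beta\Big(\frac{|\psi|}{\sqrt\eps}\Big)\frac{\psi}{|\psi|}.
\]
Note that $|a^2-\rho|\le2\eps$ and $\|\nabla a\|_{L^2}^2=O(|\log\eps|)$, and that $a=\sqrt\rho$ in case (A) for small $\eps$. On the event $|\xi_0|\ge\sqrt\eps$, $u$ belongs to the required class, $q$ and $j$ vanish outside $\mathcal B$, and the exterior of $\mathcal B$ contributes $O(\eps^2)$ to $H$.

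For $x\in\mathcal B$, we have $\E(|q|+q^2)=O(\eps)$, since $\mathbb P(|\psi|^2\le\eps)\le\eps$. Next,
\[
 |D\psi^\flat|^2\le\beta^2\Big|\IM\frac{D\psi}{\psi}\Big|^2+\frac C\eps|D\psi|^2\mathbf 1_{|\psi|^2\le\eps}.
\]
The last term has expectation $O(\eps)$. Given $(\xi(x),\xi_0)$, the first one has expectation at most $\beta^2|\psi|^{-2}(\frac12\E|Z|^2+|Y|^2)$. Since $\beta^2|\psi|^{-2}\le C/\eps$ and $\E(\beta^2|\psi|^{-2})\le|\log\eps|+C$, we get
\[
 \E|D\psi^\flat|^2\le\tfrac12(|\omega|+\delta)\l+O(\eps).
\]
Hence, for small $\eps$, and with $C$ independent of $\delta$,
\begin{equation}\label{eq:meanH}
 \E\int_{\mathcal B}e\,dx\le(L(0)+C\delta)\l .
\end{equation}

The current is $j=a^2\beta^2\IM(D\psi/\psi)$. Let $j_0=\E(j\,|\,\xi_0)$. By H\"older's inequality, $\E|j_0|\le C\,\E(|Y|/|\psi|)=O(\eps)$. Given $\xi_0$, the values of $j-j_0$ at points more than $2R_\delta\sqrt\eps$ apart are independent and centered. Since $\E|j|^2=O(\l)$, the Fourier transform of $j-j_0$ has second moment $O(\eps^{n/2}\l)$, uniformly in the frequency. As $L^1\subset H^{-2}$, we infer
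\[
 \E\big(\|q\mathbf 1_{\mathcal B}\|_{H^{-2}}+\|j\|_{H^{-2}}\big)=O(\eps|\log\eps|^{1/2}).
\]
So with probability tending to one, $|\xi_0|\ge\sqrt\eps$ and $\|q\|_{H^{-2}}+\|j\|_{H^{-2}}\le\delta\l$. By \eqref{eq:meanH} and Markov's inequality, $\int_{\mathcal B}e\le(1+\delta)(L(0)+C\delta)\l$ with probability at least $\delta/(1+\delta)$. These events intersect for small $\eps$. Letting $\delta\to0$ slowly with $\eps$, we obtain \eqref{eq:prep2} and $\limsup H(0)/\l\le L(0)$. The matching lower bound follows from Proposition~\ref{prop:static} below.

\section{Energy and vorticity at small scales}\label{sec:static}

\subsection{Jacobian estimates}

Let $K=\,]-3,3[^3$ and $0<\eta<1/2$. For a complex function $U$, set
\[
 G_\eta(U)=\frac12|\nabla U|^2+\frac{(1-|U|^2)^2}{4\eta^2},\quad
 \mathcal E_\eta(U)=\frac1{|\log\eta|}\int_KG_\eta(U),\quad
 \Jac U=\frac12\curl\IM(\overline U\nabla U).
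\]
We use two known results.

\begin{theorem}[{\cite[Theorem~2.1]{JS}}]\label{theo:JS}
Let $\Lambda\in\,]1,2]$. There exist $C,\alpha>0$ such that for $U\in H^1(]-3,3[^2)$ and $\varphi$ Lipschitz with compact support in this square,
\[
 \Big|\int\varphi\,\Jac U\Big|\le\pi\Big\lfloor\frac{\Lambda m}{\pi}\Big\rfloor\|\varphi\|_{L^\infty}+C\eta^\alpha(1+m)\|\varphi\|_{W^{1,\infty}},\qquad
 m=\int_{\operatorname{supp}\varphi}\frac{G_\eta(U)}{|\log\eta|}.
\]
\end{theorem}

\begin{theorem}[\cite{JS,ABO}]\label{theo:ABO}
Let $\eta\to0$ along a sequence, and assume $\int_OG_\eta(U_\eta)\le C|\log\eta|$ in a bounded Lipschitz domain $O\subset\R^3$. Along a subsequence, $\Jac U_\eta$ converges in the sense of distributions to a finite measure $\gamma=\tau\theta\,\mathcal H^1|_\Gamma$, where $\Gamma$ is a countably rectifiable set with unit tangent $\tau$, and $\theta>0$. Moreover $|\gamma|(O)\le\liminf|\log\eta|^{-1}\int_OG_\eta(U_\eta)$.
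\end{theorem}

\begin{lemma}\label{lem:jac}
Let $U\in H^1(K)$ and $\mathcal E=\mathcal E_\eta(U)$.
\begin{enumerate}
\item[(a)] $|\int\psi\cdot\Jac U|\le C(1+\mathcal E)\|\psi\|_{C^1}$ for all $\psi\in C^1_c(K;\R^3)$.
\item[(b)] If $\mathcal E\le1$, then $|\int\chi\,\Jac U|\le C(\mathcal E^2+\eta^{\alpha})$, with an absolute $\alpha>0$.
\item[(c)] For $\delta\in\,]0,1]$, there exist $C_\delta,\alpha_\delta>0$ such that
\[
 \Big|\int\chi\,\Jac U\Big|\le\frac{1+\delta}{|\log\eta|}\int_{B_1}(\chi+\delta)G_\eta(U)+C_\delta\eta^{\alpha_\delta}(1+\mathcal E).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The $i$-th component of $\Jac U$ is the planar Jacobian on the slices $\{y_i=s\}$. Let $m_i(s)=|\log\eta|^{-1}\int_{y_i=s}G_\eta(U)$. Suppose that $\psi$ has compact support, and that each $\psi_i$ has $W^{1,\infty}$ norm at most $C$ on these slices. Theorem~\ref{theo:JS} with $\Lambda=2$ yields
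\begin{equation}\label{eq:slice}
 \Big|\int\psi\cdot\Jac U\Big|\le\pi\sum_i\int\Big\lfloor\frac{2m_i(s)}\pi\Big\rfloor\sup_{y_i=s}|\psi_i|\,ds+C\eta^\alpha(1+\mathcal E).
\end{equation}
This gives (a).

For (b), we deform the test field so that it avoids the slices containing a vortex. Let $d_i(y)$ be the measure of $\{s<y_i:m_i(s)\ge\pi/2\}$. It is a $1$-Lipschitz function of $y_i$, and $0\le d_i\le\mathcal E$. Let $\varphi$ be $\chi$ times a constant unit vector, let $y^s=y-s\,d(y)$, and set
\begin{gather*}
 \varphi^*_i=(1-d_i')\varphi_i(y^1),\qquad f=\int_0^1\varphi(y^s)\cdot d\,ds,\\
 \psi_i=\int_0^1(1-sd_i')\sum_kd_k\,(\d_i\varphi_k-\d_k\varphi_i)(y^s)\,ds .
\end{gather*}
These functions are supported in $[-2,2]^3$. Differentiating $(1-sd_i')\varphi_i(y^s)$ in $s$, we check that $\varphi=\varphi^*+\nabla f-\psi$ almost everywhere. The gradient does not contribute to $\int\varphi\cdot\Jac U$, because $f$ is Lipschitz and $\Jac U\in L^1$ is divergence-free. For $\varphi^*$, the sum in \eqref{eq:slice} is zero. For $\psi$, it is $O(\mathcal E^2)$, since $|\psi|\le C\mathcal E$.

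For (c), rotate so that $\int\chi\,\Jac U$ is vertical. Write $\chi$ as the finite sum of the functions $\chi^k=\min((\chi-k\delta)_+,\delta)$, $k\ge0$. We have $\sum_k\delta\mathbf 1_{\operatorname{supp}\chi^k}\le(\chi+\delta)\mathbf 1_{\overline B_1}$. Apply Theorem~\ref{theo:JS} to each $\chi^k$ on horizontal slices, with $\Lambda=1+\delta$.
\end{proof}

The next lemma says that the derivatives normal to a line account for all its minimal energy. Bounds of this kind appear in \cite{Je,SS1}.

\begin{lemma}\label{lem:dir}
Assume that $\eta\to0$, that $\mathcal E_\eta(U_\eta)$ is bounded, that $\Jac U_\eta\to\gamma$, and that $|\log\eta|^{-1}\RE(\nabla U_\eta\otimes\nabla\overline U_\eta)\rightharpoonup\mathsf P$ in $K$. Then the density $\mathsf p=d\mathsf P/d|\gamma|$ satisfies $\mathsf p:\Sigma(\tau)\ge2$, $|\gamma|$-almost everywhere.
\end{lemma}

\begin{proof}
Let $\mathsf W$ be a weak limit of the potential part of $G_\eta(U_\eta)/|\log\eta|$. Let $\mathsf L$ be symmetric positive definite, and $k\ge1$. Apply Theorem~\ref{theo:ABO} on balls to $U_\eta\circ\mathsf L$, with parameter $k\eta$. Back in the original variables, this gives the inequality of measures
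\[
 \tfrac12\mathsf L^2:\mathsf P+k^{-2}\mathsf W\ge(\det\mathsf L)\,|\mathsf L^{-1}\tau|\,|\gamma| .
\]
Let $k\to\infty$, and use a countable dense set of matrices. At $|\gamma|$-almost every point, $\frac12\mathsf L^2:\mathsf p\ge(\det\mathsf L)|\mathsf L^{-1}\tau|$ for all $\mathsf L$. Take $\mathsf L=\Sigma(\tau)+s\,\tau\otimes\tau$ and let $s\to0$.
\end{proof}

\subsection{Rescaling the solution}\label{sec:zoom}

Let $(t,x)$ range over a compact subset of $\{\rho>0\}$, let $\eps^{3/4}\le r=o(\sqrt\eps)$, and set
\[
 \eta=\eps/r,\qquad\kappa=r^2/\eps,\qquad\text{so that}\quad\eta,\kappa\to0,\quad r=\eta\kappa,\quad\eps=\eta^2\kappa .
\]
For $y\in K$, define
\[
 U(y)=\rho(t,x)^{-1/2}e^{-iv(t,x)\cdot y/\eta}u(t,x+ry),\qquad
 \gamma_{t,x}=\frac1{2\eta}\curl_y\big(w(t,x+ry)\big).
\]
We also introduce the following measures on $K$:
\[
 (\mathsf P_{t,x},\mathsf Q_{t,x},\mathsf e_{t,x})=\frac{(\Pi,q^2,e)(t,x+ry)}{\rho(t,x)\eta^2|\log\eta|}\,dy,
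\]
and the quantities
\[
 E(t,x)=\mathsf e_{t,x}(K),\qquad \mathcal R(t,x)=r+\int_K(|w|+|q|)(t,x+ry)\,dy .
\]
Let $\mathsf a(y)=(v(t,x+ry)-v(t,x))/\eta=O(\kappa)$. With $Du$, $q$ and $w$ evaluated at $(t,x+ry)$, we have
\begin{gather*}
 Du=\rho(t,x)^{1/2}e^{iv(t,x)\cdot y/\eta}\,\eta\,(\nabla-i\mathsf a)U,\qquad \rho(t,x)(|U|^2-1)=q+O(r),\\
 \IM(\overline U\nabla U)=w/\eta+\mathsf a+O\big(\kappa(r+|w|+|q|)\big).
\end{gather*}
The first line shows that for $k$ fixed with $k^2\ge2/\rho$, for $\delta>0$ and for small $\eps$,
\begin{equation}\label{eq:GL}
 \mathcal E_\eta(U)\le C(E+\kappa^2),\qquad
 G_{k\eta}(U)\le(1+\delta)\frac{e(t,x+ry)}{\rho(t,x)\eta^2}+C_\delta\kappa^2 .
\end{equation}
The second line shows that
\begin{equation}\label{eq:comp}
 \Big\|\Jac U-\gamma_{t,x}-\frac\kappa2\,\omega(t,x+r\,\cdot)\Big\|_{C^1_c(K)^*}\le C\kappa\mathcal R .
\end{equation}
In particular,
\begin{equation}\label{eq:flux}
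 \omega^\eps*\chi_r=\frac2\kappa\langle\gamma_{t,x},\chi\rangle+\omega*\chi_r=\frac2\kappa\int\chi\,\Jac U+O(\mathcal R).
\end{equation}
Suppose that $e/\l$ is bounded in $L^1_{\rm loc}$, either at a fixed time or in space-time. Then, in the same sense and by \eqref{eq:wbound},
\begin{equation}\label{eq:L1}
 E=O(\kappa),\quad |w|+|q|=O(\sqrt\l),\quad\mathcal R\to0\quad\text{in }L^1_{\rm loc},
\end{equation}
and $\omega^\eps*\chi_r\to\omega$ in the sense of distributions.

\begin{proposition}\label{prop:static}
Fix $t$, assume $H(t)=O(\l)$, and let $r$ be as in Theorem~\ref{theo:main}. Then $\omega^\eps(t)*\chi_r$ is bounded in $L^1_{\rm loc}(\{\rho(t)>0\})$. If $|\omega^\eps(t)*\chi_r|\rightharpoonup\mathbf m$ and $e(t)/\l\rightharpoonup\mathbf e_t$ in this set along a subsequence, then
\[
 \rho|\omega|\le\rho\,\mathbf m\le4\,\mathbf e_t .
\]
In particular, $\liminf H(t)/\l\ge L(t)$.
\end{proposition}

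\begin{proof}
Combine \eqref{eq:flux}, Lemma~\ref{lem:jac}(c) with parameter $k\eta$, and \eqref{eq:GL}:
\[
 |\omega^\eps*\chi_r|\le\frac{2(1+\delta)^2}{\rho\,\eps|\log k\eta|}\int_{B_1}(\chi(y)+\delta)\,e(t,x+ry)\,dy
 +C_\delta\Big(\kappa+\mathcal R+\frac{\eta^{\alpha_\delta}}\kappa(1+E)\Big).
\]
Since $\kappa=\eps^{o(1)}$, the last term goes to zero in $L^1_{\rm loc}$, and $|\log k\eta|/|\log\eps|\to1/2$. Let $\eps\to0$, then $\delta\to0$, to get $\rho\,\mathbf m\le4\mathbf e_t$. The inequality $|\omega|\le\mathbf m$ follows from lower semicontinuity.
\end{proof}

Together with Lemma~\ref{lem:H} and \S\ref{sec:data}, this proves the first two points of Theorem~\ref{theo:main}.

\section{The stress carried by vortex lines}\label{sec:stress}

The following result is local. It involves neither initial nor boundary conditions.

\begin{theorem}\label{theo:local}
Let $\mathcal O\subset\R\times\R^3$ be open, let $V$ be smooth, and let $(\rho,v)$ be a smooth solution of \eqref{eq:euler} in $\mathcal O$ with $\rho>0$. Let $u^\eps$ solve \eqref{eq:gp} in $\mathcal O$, and be locally in $C_tH^2_x$. Assume that along a sequence $\eps\to0$, $\Pi^\eps/\l\rightharpoonup\mathbf P$ and $(q^\eps)^2/\l\rightharpoonup\mathbf Q$ as Radon measures in $\mathcal O$, and let $\mathbf e=\frac12(\tr\mathbf P+\mathbf Q)$. Then, with an absolute constant $C_0$,
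\begin{equation}\label{eq:key}
 \Big|\mathbf P-\frac14\rho\,\Sigma(\omega)\Big|+\mathbf Q\le C_0\Big(\mathbf e-\frac14\rho|\omega|\Big).
\end{equation}
\end{theorem}

Throughout this section, $A$ is a constant symmetric matrix with Euclidean norm $|A|\le1$.

\subsection{A strain field attached to the lines}

For a unit vector $\tau$, $\Sigma(\tau)$ is the projection onto $\tau^\perp$. Set
\[
 N(\xi)=A:\Sigma(\xi),\qquad A_\tau=\Sigma(\tau)A\Sigma(\tau)-\tfrac12N(\tau)\Sigma(\tau),\qquad a_\tau=\Sigma(\tau)A\tau,
\]
and consider the quadratic vector field
\[
 P_\tau(y)=\tfrac12\big((A_\tau y\times y)\cdot\tau\big)\tau+\tfrac23(a_\tau\cdot y)\,\tau\times y .
\]
It is invariant under translations along $\tau$. In a basis where $\tau$ is vertical and $A_\tau$ is diagonal, one checks that $\curl P_\tau=A_\tau y+2(a_\tau\cdot y)\tau$. If $\nabla^{\rm s}$ denotes the symmetric gradient, this gives
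\begin{equation}\label{eq:Btau}
 B_\tau:=\nabla^{\rm s}\curl P_\tau=A-\tfrac12N(\tau)\Sigma(\tau)-(A\tau\cdot\tau)\,\tau\otimes\tau .
\end{equation}
The component of the stress along $B_\tau$ is the one which the excess energy fails to control linearly. We shall see that it has zero average.

Let $\mathcal P$ be the space of polynomial vector fields of degree at most two, and fix a Euclidean norm on its dual $\mathcal P^*$. For $z\in B_1$, $\theta>0$ and $|\tau|=1$, we call
\begin{equation}\label{eq:line}
 m(p)=\theta\int_\R(\chi p)(z+s\tau)\cdot\tau\,ds,\qquad p\in\mathcal P,
\end{equation}
a \emph{line element} of $\mathcal P^*$.

\begin{lemma}\label{lem:Psi}
There exists $\Psi:\mathcal P^*\to\R$, positively homogeneous of degree one and smooth away from the origin, such that $|d\Psi|\le C$ with $C$ independent of $A$, and
\[
 d\Psi(m)=P_\tau(\cdot-z)\in\mathcal P\qquad\text{for every line element \eqref{eq:line}}.
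\]
\end{lemma}

\begin{proof}
Let $m_0\in\R^3$ be the restriction of $m\in\mathcal P^*$ to constant fields. Line elements satisfy $0<|m|\le C_1|m_0|$, with $C_1$ absolute. When $m_0\ne0$, define $\tau(m)=m_0/|m_0|$, and $c(m)\in\R^3$ by $c_k(m)=m(y_k\tau(m))/|m_0|$. With $\zeta$ as in \S\ref{sec:data}, set
\[
 \Psi(m)=\zeta\big(3C_1|m_0|/|m|\big)\;m\big(P_{\tau(m)}(\cdot-c(m))\big),
\]
and $\Psi=0$ where $m_0=0$. At a line element, the cutoff is locally equal to one, $\tau(m)=\tau$, and $c(m)$ lies on the line $z+\R\tau$. For $y\in B_1$ on this line,
\[
 |P_{\tau'}(y-c')|\le C\big(|\tau'-\tau|+|c'-c(m)|\big)^2 .
\]
So the variations of $\tau(m)$ and $c(m)$ do not contribute to $d\Psi(m)$, which is therefore $P_\tau(\cdot-c(m))=P_\tau(\cdot-z)$.
\end{proof}

For $\sigma\in\,]0,1/2]$, let $\Psi_\sigma(m)=\zeta(|m|/\sigma)\Psi(m)$. This function is smooth, with $|\Psi_\sigma(m)|\le C|m|$ and $|d\Psi_\sigma|\le C$, uniformly in $\sigma$. For $p\in\mathcal P$, write $\mathcal Dp=\nabla^{\rm s}\curl(\chi p)$. Given a vector distribution $\gamma$ on $K$, define $m_\sigma(y)\in\mathcal P^*$ for $|y|\le3/2$, and then $B_\sigma[\gamma](y)$ for $|y|\le1$, by
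\begin{align*}
 m_\sigma(y)(p)&=\frac1\sigma\Big\langle\gamma,(\chi p)\Big(\frac{\cdot-y}\sigma\Big)\Big\rangle,\\
 B_\sigma[\gamma](y)&=\int_{B_1}\mathcal D\big[d\Psi_\sigma(m_\sigma(y-\sigma z))\big](z)\,dz .
\end{align*}
In the last integral, $\mathcal D$ is applied to the polynomial in brackets, and the result is evaluated at $z$. The matrix $B_\sigma[\gamma]$ is traceless, and is bounded by an absolute constant.

\begin{lemma}\label{lem:B}
If $\gamma$ is as in Theorem~\ref{theo:ABO}, then $B_\sigma[\gamma](y)\to B_{\tau(y)}$ as $\sigma\to0$, for $|\gamma|$-almost every $y\in B_1$.
\end{lemma}

\begin{proof}
At $|\gamma|$-almost every $y$, the blow-ups of $\gamma$ converge to $\tau\theta\,\mathcal H^1|_{\R\tau}$, with $\tau=\tau(y)$ and $\theta=\theta(y)$ \cite[\S2.11]{AFP}. Hence for each $z\in B_1$, $m_\sigma(y-\sigma z)$ converges to the line element \eqref{eq:line}. By Lemma~\ref{lem:Psi}, the integrand converges to $\mathcal D[P_\tau(\cdot-z)](z)$. This equals $\chi(z)B_\tau$, since $P_\tau$ vanishes to second order at the origin. We conclude by dominated convergence.
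\end{proof}

\subsection{A consequence of the momentum balance}

The next lemma is the only place in this section where \eqref{eq:gp} is used. It plays the role that the Pohozaev identity plays for stationary vortices. Let $r$ be as in \S\ref{sec:zoom}, fix $\sigma$, and let $\ell=\sigma r$. Define
\begin{gather*}
 m^\eps(t,x)(p)=\frac\ell{2\eps}\int w(t,x+\ell z)\cdot\curl(\chi p)(z)\,dz,\qquad p^\eps=d\Psi_\sigma(m^\eps),\\
 B^\eps(t,x)=\int_{B_1}\mathcal D\big[p^\eps(t,x-\ell z)\big](z)\,dz .
\end{gather*}
A change of variables shows that for $\gamma=\gamma_{t,x}$, we have $m_\sigma(y)=m^\eps(t,x+ry)$. Hence
\begin{equation}\label{eq:BB}
 B_\sigma[\gamma_{t,x}](y)=B^\eps(t,x+ry).
\end{equation}

\begin{lemma}\label{lem:null}
For fixed $\sigma$, $\l^{-1}B^\eps:\Pi^\eps\rightharpoonup0$ as measures in $\mathcal O$.
\end{lemma}

\begin{proof}
Let $\mathcal F=\eps\Psi_\sigma(m^\eps)$. We have $|\mathcal F|\le C\ell\int_{B_1}|w(t,x+\ell z)|\,dz$. By \eqref{eq:L1}, and since $\ell\le\sqrt\eps$,
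\begin{equation}\label{eq:F}
 \mathcal F=O(\ell\sqrt\l)=o(\l)\quad\text{in }L^1_{\rm loc}.
\end{equation}
Let $X=\curl(\chi\,p^\eps(t,x))$. As a function of $z$, it is divergence-free, supported in $\overline B_1$, and bounded in every $C^k$. By the chain rule,
\[
 (\d_t+v\cdot\nabla)\mathcal F(t,x)=\frac\ell2\int\big(\d_tw+v(t,x)\cdot\nabla w\big)(t,x+\ell z)\cdot X(z)\,dz .
\]
Insert \eqref{eq:w}, and integrate by parts in $z$. Below, integrals are over $B_1$, and $w,q,S,\rho$ are evaluated at $(t,x+\ell z)$.
\begin{itemize}
\item The terms $(v(t,x)-v(t,x+\ell z))\cdot\nabla w$ and $w\cdot\nabla v$ give $O(\ell\int|w|)$.
\item The term $\nabla q$ gives zero, because $\DIV X=0$.
\item The term $\frac{\eps^2}{4\rho}\nabla\Delta(\rho+q)$ gives $O(\ell\eps^2+\eps^2\ell^{-1}\int|q|)$. Indeed, since $\DIV X=0$, the first derivative falls on $1/\rho$.
\item The term $-\rho^{-1}\DIV S$ gives $\frac12\int\rho^{-1}S:\nabla^{\rm s}X+O(\ell\int|S|)$.
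\end{itemize}
Since $\eps\le\ell\le\sqrt\eps$ for small $\eps$, all these errors are $o(\l)$ in $L^1_{\rm loc}$. Multiply by $g\in C_c^\infty(\mathcal O)$, integrate, and use \eqref{eq:F}:
\[
 \iiint g(t,x)\,(\rho^{-1}S)(t,x+\ell z):\mathcal D\big[p^\eps(t,x)\big](z)\,dz\,dx\,dt=o(\l).
\]
Change $x$ into $x-\ell z$, and replace $g(t,x-\ell z)$ by $g(t,x)$, at a cost $O(\ell\l)$. We obtain $\iint g\rho^{-1}S:B^\eps=o(\l)$. As $B^\eps$ is traceless, $S:B^\eps=\Pi:B^\eps$. This quantity is $O(\l)$ in $L^1_{\rm loc}$, so the convergence extends to continuous test functions.
\end{proof}

\subsection{An inequality for limit profiles}

Fix a unit vector $\tau_0$. Let $C_0$ be a large constant, and $\nu=C_0\tau_0-\nabla N(\tau_0)$. A \emph{profile} is a triple $(\mathsf P,\mathsf Q,\gamma)$ on $K$, made of a nonnegative symmetric matrix measure, a nonnegative measure and a vector distribution. With $\mathsf e=\frac12(\tr\mathsf P+\mathsf Q)$, set
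\[
 F_\sigma(\mathsf P,\mathsf Q,\gamma)=\int\chi\,\big(A-B_\sigma[\gamma]\big):d\mathsf P+\int\chi\,d\mathsf Q-C_0\int\chi\,d\mathsf e+\nu\cdot\langle\gamma,\chi\rangle .
\]

\begin{lemma}\label{lem:prof}
If $C_0$ is a large enough absolute constant, then $F_\sigma\le\nu\cdot\langle\gamma,\chi\rangle$ for every profile. If $(\mathsf P,\gamma)$ is as in Lemma~\ref{lem:dir}, then $\limsup_{\sigma\to0}F_\sigma\le0$.
\end{lemma}

\begin{proof}
The first claim holds as soon as $C_0\ge2$ and $C_0\ge2|A-B_\sigma[\gamma]|$. For the same reason, $\mathsf Q$ and the part of $\mathsf P$ singular with respect to $|\gamma|$ contribute nonpositive terms. By Lemma~\ref{lem:B},
\[
 \limsup_{\sigma\to0}F_\sigma\le\int\chi\Big((A-B_\tau):\mathsf p-\frac{C_0}2\tr\mathsf p+\nu\cdot\tau\Big)d|\gamma| .
\]
By \eqref{eq:Btau}, the bracket equals
\[
 \tfrac12\big(N(\tau)-C_0\big)\,\mathsf p:\Sigma(\tau)+\big(A\tau\cdot\tau-\tfrac12C_0\big)\,\mathsf p\tau\cdot\tau+\nu\cdot\tau .
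\]
By Lemma~\ref{lem:dir}, for $C_0$ large this is at most
\[
 N(\tau)-C_0+\nu\cdot\tau=N(\tau)-\nabla N(\tau_0)\cdot\tau-\tfrac12C_0|\tau-\tau_0|^2 .
\]
Since $N$ is homogeneous of degree one and smooth away from the origin, we have $N(\tau)-\nabla N(\tau_0)\cdot\tau\le C|\tau-\tau_0|^2$ on the sphere. So the bracket is nonpositive for $C_0$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:local}}

We average Lemma~\ref{lem:prof} over the base point $(t,x)$. The use of measures on a space of profiles is borrowed from \cite{AM,SS2}.

Fix a nonnegative $g\in C_c^\infty(\mathcal O)$, with support $\mathcal K$. Fix $M$ large, and $\delta>0$ so small that $\delta<1/8$ and $4\delta<\alpha(\frac12-2\delta)$, with $\alpha$ as in Lemma~\ref{lem:jac}(b). The constants $C$ do not depend on $\eps,\sigma,M,\delta$. We extract subsequences freely.

\smallbreak\noindent\emph{Step 1: choice of the scale.}
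On a compact neighborhood of $\mathcal K$, write $w=w_1+w_2$ with $w_1=w\mathbf 1_{|q|\le1}$, and extend both terms by zero. By \eqref{eq:wbound}, the space-time norms satisfy $\|w_1\|_{L^2}^2+\|w_2\|_{L^1}\le C\l$. By Plancherel's theorem,
\[
 \int_0^\infty r^2\|\curl(w_1*\chi_r)\|_{L^2}^2\,\frac{dr}r\le C\eps|\log\eps| .
\]
Hence there is $r\in[\eps^{1/2+2\delta},\eps^{1/2+\delta}]$ such that
\begin{equation}\label{eq:scale}
 \kappa\,\|\curl(w_1*\chi_r)\|_{L^2}^2\le C/\delta,\qquad\|\curl(w_2*\chi_r)\|_{L^1}\le C\l/r\to0 .
\end{equation}
We use this $r$ in \S\ref{sec:zoom}. Then $\eta^\alpha/\kappa\to0$, and we may assume that $|\log\eta|/|\log\eps|$ converges to some $s\in[\frac12-2\delta,\frac12-\delta]$.

\smallbreak\noindent\emph{Step 2: the vorticity is carried by profiles of moderate energy.}
Let
\[
 \mathcal G=\{(t,x)\in\mathcal K:1/M\le E(t,x)\le M\}.
\]
By \eqref{eq:L1}, $|\mathcal G|\le CM\kappa$ and $|\mathcal K\cap\{E>M\}|\le C\kappa/M$. On the latter set, we use \eqref{eq:scale} and the Cauchy--Schwarz inequality. On $\{E<1/M\}$, we use \eqref{eq:flux}, Lemma~\ref{lem:jac}(b) and \eqref{eq:GL}, which give
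\[
 |\omega^\eps*\chi_r|\le C\Big(\frac{E}{M\kappa}+\kappa^3+\frac{\eta^\alpha}\kappa+\mathcal R\Big).
\]
Altogether,
\begin{equation}\label{eq:bad}
 \limsup_{\eps\to0}\iint_{\mathcal K\setminus\mathcal G}|\omega^\eps*\chi_r|\le\frac C{\sqrt{\delta M}}+\frac CM .
\end{equation}

\smallbreak\noindent\emph{Step 3: averaging.}
Consider
\[
 I^\eps_\sigma=\frac1\kappa F_\sigma(\mathsf P_{t,x},\mathsf Q_{t,x},\gamma_{t,x})+\frac12\,\nu\cdot(\omega*\chi_r).
\]
By \eqref{eq:BB} and \eqref{eq:flux},
\[
 I^\eps_\sigma=\frac{\big((A-B^\eps):\Pi+q^2-C_0e\big)*\chi_r}{\rho\,\eps|\log\eta|}+\frac12\,\nu\cdot(\omega^\eps*\chi_r).
\]
Lemma~\ref{lem:null} shows that for every $\sigma$,
\begin{equation}\label{eq:I}
 \iint g\,I^\eps_\sigma\to I:=\frac1s\int\frac g\rho\,d\big(A:\mathbf P+\mathbf Q-C_0\mathbf e\big)+\frac12\iint g\,\nu\cdot\omega .
\end{equation}
The limit $I$ does not depend on $\sigma$.

Outside $\mathcal G$, we use $I^\eps_\sigma\le\frac12\nu\cdot(\omega^\eps*\chi_r)$, which follows from Lemma~\ref{lem:prof}, together with \eqref{eq:bad}.

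On $\mathcal G$, $\mathcal R\to0$ uniformly, by \eqref{eq:wbound}. By \eqref{eq:GL}, \eqref{eq:comp} and Lemma~\ref{lem:jac}(a), the corresponding profiles lie in the set
\[
 \mathcal X=\big\{(\mathsf P,\mathsf Q,\gamma):\ \mathsf e(K)\le M,\ \|\gamma\|_{C^1_c(K)^*}\le CM\big\},
\]
which is compact and metrizable for the weak-$*$ topology. Convergence in $\mathcal X$ implies uniform convergence of $m_\sigma$, hence of $B_\sigma[\gamma]$. So each $F_\sigma$ is continuous on $\mathcal X$. These functions are also bounded, uniformly in $\sigma$.

Let $\mathfrak m^\eps$ be the image of $\kappa^{-1}g\mathbf 1_{\mathcal G}\,dt\,dx$ under $(t,x)\mapsto(\mathsf P_{t,x},\mathsf Q_{t,x},\gamma_{t,x})$. It does not depend on $\sigma$, and its mass is at most $CM$. We may assume $\mathfrak m^\eps\rightharpoonup\mathfrak m$. Every point $(\mathsf P,\mathsf Q,\gamma)$ of the support of $\mathfrak m$ is a limit of profiles based at points $(t_\eps,x_\eps)\in\mathcal G$. For the associated functions $U$, $\mathcal E_\eta(U)$ is bounded, $\Jac U\to\gamma$ by \eqref{eq:comp}, and $\|\mathsf aU\|_{L^2(K)}\to0$. Hence $(\mathsf P,\gamma)$ is as in Lemma~\ref{lem:dir}. Since $|\mathcal G|\to0$, Lemma~\ref{lem:prof} and Fatou's lemma yield
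\[
 \limsup_{\sigma\to0}\,\lim_{\eps\to0}\iint_{\mathcal G}g\,I^\eps_\sigma=\limsup_{\sigma\to0}\int_{\mathcal X}F_\sigma\,d\mathfrak m\le0 .
\]
We conclude that $I\le C(\delta M)^{-1/2}+C/M$.

\smallbreak\noindent\emph{Step 4: conclusion.}
Take $M=\delta^{-2}$ and let $\delta\to0$. Then $s\to1/2$ in \eqref{eq:I}. As $g$ is arbitrary,
\[
 A:\mathbf P+\mathbf Q-C_0\mathbf e+\tfrac14\rho\,\big(C_0\tau_0-\nabla N(\tau_0)\big)\cdot\omega\le0 .
\]
Pass to densities with respect to $\mathbf e+dt\,dx$, and use a countable dense set of pairs $(A,\tau_0)$. At almost every point, the inequality holds for all $(A,\tau_0)$. Choose $\tau_0$ such that $\omega=|\omega|\tau_0$. Then $\nabla N(\tau_0)\cdot\omega=A:\Sigma(\omega)$, by homogeneity. Taking the supremum over $A$ gives \eqref{eq:key}.\qed

\section{Semi-classical analysis}\label{sec:semi}

\begin{proof}[End of the proof of Theorem~\ref{theo:main}]
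Assume \eqref{eq:prep}. By Lemma~\ref{lem:H}, the functions $H^\eps/\l$ are uniformly bounded and uniformly Lipschitz. Let $\mathcal O_t=\{(t',x):0<t'<t,\ \mu(t',x)>0\}$. Along a subsequence, $H^\eps/\l$ converges uniformly to some $\mathbf h$, and the measures of Theorem~\ref{theo:local} exist in $\mathcal O_T$. (If $n=2$, we apply that theorem in $\mathcal O_T\times\R$.) These measures give no mass to time slices, and $\mathbf e(\mathcal O_t)\le\int_0^t\mathbf h$.

Divide \eqref{eq:dH} by $\l$, with $g\in C_c(\mathcal O_T)$, and integrate over $[0,t]$. Let $\eps\to0$, then let $g$ increase to $\mathbf 1_{\mathcal O_T}$:
\[
 \mathbf h(t)-\mathbf h(0)\le-\int_{\mathcal O_t}\nabla v:d\big(\mathbf P+\tfrac12\mathbf QI\big)+C\Big(\int_0^t\mathbf h-\mathbf e(\mathcal O_t)\Big).
\]
By \eqref{eq:key} and \eqref{eq:dL}, the first term on the right is at most
\[
 L(t)-L(0)+C\Big(\mathbf e(\mathcal O_t)-\int_0^tL\Big).
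\]
Both brackets are nonnegative, so we may use the same constant in front of them. Thus
\[
 (\mathbf h-L)(t)\le(\mathbf h-L)(0)+C\int_0^t(\mathbf h-L).
\]
We know that $\mathbf h\ge L$, with equality at $t=0$. By Gronwall's lemma, $\mathbf h=L$.

It follows that $\mathbf e(\mathcal O_T)=\int_0^TL$, so the right-hand side of \eqref{eq:key} vanishes: $\mathbf P=\frac14\rho\Sigma(\omega)$ and $\mathbf Q=0$. Also $\mathbf e(\mathcal O_T)=\int_0^T\mathbf h$, which means that no part of $e^\eps/\l$ escapes from the compact subsets of $\mathcal O_T$. This gives \eqref{eq:stress}.

Finally, fix $t$. In Proposition~\ref{prop:static}, the mass of $\mathbf e_t$ is at most $\mathbf h(t)=L(t)$. So both inequalities there are equalities, which is \eqref{eq:feynman}. All the limits are determined, hence the whole family converges.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BK}]
System \eqref{eq:lin} is symmetrized by $\operatorname{diag}(1,\rho I)$, and its coefficients are bounded with all their derivatives. So it is well posed in every $H^s$, $s\in\R$, and so is its adjoint. By \eqref{eq:w}, $(q,w)$ solves it with a source $f^\eps$ such that
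\begin{equation}\label{eq:source}
 f^\eps=-\rho^{-1}\DIV S+O(\eps^2)\ \text{ in }H^{-3},\qquad\|f^\eps\|_{H^{-3}}\le C(H+\eps^2).
\end{equation}
With \eqref{eq:prep2}, $(q,w)/\l$ is therefore bounded in $C([0,T];H^{-3})$. Let $(\Theta_0,\Theta)$ solve the homogeneous adjoint system on $[0,t]$, with arbitrary data in $C_c^\infty$ at time $t$. Then
\[
 \frac1\l\int(q\,\Theta_0+w\cdot\Theta)(t)\,dx=\int_0^t\!\!\int\frac S\l:\nabla\Big(\frac\Theta\rho\Big)+o(1).
\]
By \eqref{eq:stress}, this converges to $\int_0^t\!\int f\cdot\Theta=\int(\rho_1\Theta_0+v_1\cdot\Theta)(t)\,dx$. We conclude with the identity $J-\rho v=qv+\rho w$.
\end{proof}

\section{On the wave function}\label{sec:wave}

We prove Theorem~\ref{theo:wave}. Let $a=ue^{-i\phi/\eps}$ and $b=\tilde ae^{i\phi_1}$. By Lemma~\ref{lem:H}, $H\le Ch$. Since $a_0^\eps$ is bounded, $\|w(0)\|_{L^2}\le C\sqrt h$ and $\|b\|_{L^\infty}\le C$. Hence
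\[
 \|\eps\nabla a\|_{L^2}+\|q\|_{L^2}+\|(\tilde q,\tilde w)\|_{L^2}\le C\sqrt h .
\]
Because $\nabla v$ is symmetric, $z=\tilde w-\eps\nabla\phi_1$ solves $\d_tz+v\cdot\nabla z+z\cdot\nabla v=0$. So $\|\eps\nabla\phi_1\|_{L^2}\le C\sqrt h$. As $\tilde a/\sqrt\rho$ is transported by $v$, and $h\ge\eps^2$, we get $\|\eps\nabla b\|_{L^2}\le C\sqrt h$.

By \eqref{eq:source}, $\|q-\tilde q\|_{H^{-3}}\le Ch$. Interpolating with the $L^2$ bound,
\begin{equation}\label{eq:interp}
 \|q-\tilde q\|_{H^{-1}}\le Ch^{2/3}.
\end{equation}

The difference $c=a-b$ vanishes at $t=0$, and solves
\[
 \d_tc+v\cdot\nabla c+\frac12c\DIV v=\frac{i\eps}2\Delta a-\frac i\eps\tilde q\,c-\frac i\eps(q-\tilde q)a .
\]
For fixed $\eps$, the right-hand side is in $L^\infty([0,T];L^2)$. So $c\in C([0,T];L^2)$, and
\[
 \frac d{dt}\|c\|_{L^2}^2\le\frac{Ch}\eps+\frac2\eps\Big|\int(q-\tilde q)\IM(\overline b\,a)\Big| .
\]
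We have no uniform bound for $a$ in $L^\infty$, so we truncate. Let $a^\flat$ be the projection of $a$ onto the disc of radius $R$, where the constant $R\ge1$ bounds $|b|$ and $\sqrt\rho$. Then $|a-a^\flat|\le|q|$, so replacing $a$ by $a^\flat$ costs $Ch/\eps$. Moreover, $|\nabla a^\flat|\le|\nabla a|$ and $|\IM(\overline b\,a^\flat)|\le R|c|$. Hence
\[
 \|\IM(\overline b\,a^\flat)\|_{H^1}\le C\big(\|c\|_{L^2}+\sqrt h/\eps\big).
\]
With \eqref{eq:interp}, and since $\eps^2\le h\le1$,
\[
 \frac d{dt}\|c\|_{L^2}^2\le\frac{Ch}\eps+\frac{Ch^{2/3}}\eps\Big(\|c\|_{L^2}+\frac{\sqrt h}\eps\Big)\le\|c\|_{L^2}^2+\frac{Ch^{7/6}}{\eps^2}.
\]
Gronwall's lemma completes the proof.\qed

\end{document}
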